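# Systems of quadratic forms beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R\ge2$ real quadratic forms in $n\ge4R$ variables define a smooth complete intersection. We determine the asymptotic distribution of their joint values at integer points. This proves the quantitative Oppenheim conjecture for every irrational system of this kind, with no Diophantine condition. For integral systems it proves the Hardy–Littlewood formula, the Hasse principle and weak approximation at $n=4R$, where square-root cancellation is not enough. In particular, it covers all smooth intersections of two quadrics in $\mathbb P^7$.

## 1. Introduction

Let $Q=(Q_1,\dots,Q_R)$, where $Q_i(x)=\frac12x^TA_ix$ and the $A_i$ are real symmetric $n\times n$ matrices. Put $A(\alpha)=\sum\alpha_iA_i$. We call $Q$ *smooth* if it defines a smooth complete intersection in $\mathbb P^{n-1}(\mathbb C)$, that is, if
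$$Q(x)=0,\quad A(\alpha)x=0\quad\text{has no solution with } x\in\mathbb C^n\setminus\{0\},\ \alpha\in\mathbb C^R\setminus\{0\}.\tag{S}$$
We call $Q$ *irrational* if no $A(\alpha)$ with $\alpha\in\mathbb R^R\setminus\{0\}$ is a rational matrix. This is necessary for $Q(\mathbb Z^n)$ to be dense in $\mathbb R^R$.

### Previous results

For one irrational indefinite form, Margulis proved the Oppenheim conjecture, and Eskin, Margulis and Mozes [EMM] proved its quantitative version. Bandi, Ghosh and Han [BGH] describe the quantitative problem for systems as wide open. They solve it for *almost every* system consisting of one polynomial of a given shape and several linear forms. Individual pairs of a quadratic and a linear form are treated in [HLM].

For several quadratic forms, Gorodnik [Go] conjectured an analogue of Margulis's theorem. The common orthogonal group is typically finite, so the usual dynamical approach is unavailable. The best general result is due to Müller [Mü1, Mü2]. It requires every nonzero form in the real pencil to have rank greater than $8R$, which smoothness guarantees when $n\ge9R$.

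For smooth integral systems, the Hardy–Littlewood formula was known in the following ranges.

| Authors | Range |
|---|---|
| Birch [Bi] | $n\ge2R^2+3R$ |
| Munshi [Mu] | $R=2$, $n\ge11$ |
| Rydin Myerson [RM] | $n\ge9R$ |
| Li, Rydin Myerson, Vishe [LRV] | $R=2$, $n\ge10$, and $n=9$ under generalized Lindelöf |
| Kim, Yeon [KY] | $n\ge4R+1$ |

The last range is the square-root barrier. An exponential sum over a box of side $P$ typically has size $P^{n/2}$, while the main term has size $P^{n-2R}$. So when $n\le4R$ one cannot treat the minor arcs by taking absolute values.

### New results

Write $e(t)=e^{2\pi it}$. For $w\in C_c^\infty(\mathbb R^n)$ put
$$I_w(\theta)=\int w(x)e(\theta\cdot Q(x))\,dx,\qquad J_w(\zeta)=\int_{\mathbb R^R}I_w(\theta)e(-\theta\cdot\zeta)\,d\theta .$$
Let $\sigma_\infty$ be the real density (Leray measure) on $\{Q=0\}$, so that $\int w\,d\sigma_\infty=J_w(0)$. Let $\Omega$ be the unit ball of any norm. In the theorems below, $\sigma_\infty(\Omega)$ is finite, and it is positive exactly when $Q$ has a nonzero real zero.

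**Theorem 1.** *Let $R\ge2$ and $n\ge4R$, and let $Q$ be smooth and irrational. For every bounded box $\mathcal I\subset\mathbb R^R$,*
$$\#\{x\in\mathbb Z^n\cap P\Omega:Q(x)\in\mathcal I\}=\big(\sigma_\infty(\Omega)\operatorname{vol}\mathcal I+o(1)\big)P^{n-2R}\qquad(P\to\infty).$$
*If $Q$ has a nonzero real zero, then $Q(\mathbb Z^n)$ is dense in $\mathbb R^R$, and for some $c_Q>0$,*
$$\sup_{|\xi|\le c_QP^2}\ \min_{x\in\mathbb Z^n,\ |x|\le P}|Q(x)-\xi|\longrightarrow0 .$$

**Theorem 2.** *Let $R\ge2$ and $n\ge4R$, and let $Q$ be smooth with integer coefficients. Uniformly in $m\in\mathbb Z^R$,*
$$\sum_{x\in\mathbb Z^n,\ Q(x)=m}w(x/P)=\big(\mathfrak S(m)J_w(m/P^2)+o(1)\big)P^{n-2R},$$
*where $\mathfrak S(m)$ is the absolutely convergent product of $p$-adic densities. Moreover,*
$$\#\{x\in\mathbb Z^n\cap P\Omega:Q(x)=0\}=\big(\mathfrak S(0)\sigma_\infty(\Omega)+o(1)\big)P^{n-2R},$$
*and the projective variety $Q=0$ satisfies the Hasse principle and weak approximation over $\mathbb Q$.*

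Theorem 1 lowers the number of variables for smooth systems from $9R$ to $4R$. In Theorem 2 the new case is $n=4R$, where it gives the Manin–Peyre asymptotic. For $R=2$ the Hasse principle in eight variables was known by algebraic methods [HB], but to my knowledge the count was not. For $R\ge3$ the Hasse principle in $4R$ variables also appears to be new. We obtain no rate of convergence, whereas [KY] obtain a power saving for integral systems with $n>4R$.

The hypothesis $R\ge2$ is essential. For $R=1$ and $n=4$, the asymptotic in Theorem 1 fails for some forms of signature $(2,2)$ [EMM], and $x_1x_2-x_3x_4$ has $\asymp P^2\log P$ zeros.

Both theorems follow from a statement about arbitrary real systems. Fix $x_0\in\mathbb Q^n$ and put
$$S(\alpha)=\sum_{x\in x_0+\mathbb Z^n}w(x/P)\,e(\alpha\cdot Q(x)).$$
Let $\mathcal R=\{a\in\mathbb R^R:A(a)\text{ is rational}\}$. For $a\in\mathcal R$, let $G(a)$ be the mean of the periodic function $e(a\cdot Q(x))$ on $x_0+\mathbb Z^n$.

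**Theorem 3.** *Let $R\ge2$ and $n\ge4R$, let $Q$ be smooth, and let $\varphi\in C_c(\mathbb R^R)$. For each fixed $C$, uniformly for $|\xi|\le CP^2$,*
$$P^{2R-n}\int\varphi(\alpha)S(\alpha)e(-\alpha\cdot\xi)\,d\alpha=J_w(\xi/P^2)\sum_{a\in\mathcal R}\varphi(a)G(a)e(-a\cdot\xi)+o(1).$$
*The series and the integral defining $J_w$ converge absolutely.*

### Method

On the symplectic space $\mathbb R^n\times\mathbb R^n$ define
$$a_T(x,y)=(x/T,Ty),\qquad u(\alpha)(x,y)=(x,y+A(\alpha)x),\qquad g_T(\alpha)=a_Tu(\alpha).$$
For a lattice $\Lambda$, let $H(\Lambda)=\max_\Delta|\Delta|^{-1}$. Here $\Delta$ runs over primitive sublattices of all ranks, $|\Delta|$ is the covolume of $\Delta$ in its span, and $|\{0\}|=1$. This height controls the size of $S(\alpha)$.

**Theorem 4.** *Let $R\ge2$ and $n>2R$, let $Q$ be smooth, and put $\kappa=2R/n$. There is $\delta>0$ such that, for every unit cube $\mathcal C\subset\mathbb R^R$ and all $P,K\ge1$,*
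$$\operatorname{vol}\{\alpha\in\mathcal C:H(g_P(\alpha)\mathbb Z^{2n})\ge K\}\ll K^{-\kappa}\big(K^{-\delta}+(K/P^n)^\delta\big).$$

Kim and Yeon bound the moments of $H$ of order less than $\kappa$ by $P^\varepsilon$. Theorem 4 shows that the critical moment, of order $\kappa$, is bounded, and that its mass comes only from bounded heights and heights comparable to $P^n$. The latter form the major arcs. At bounded height we use Ratner's theorem to show that the integral of $S$ cancels.

Several ideas come from earlier work. Height inequalities originate in [EMM] and were applied to theta sums in [BGHM, KY]; we use a maximum version, as in [BQ]. Combining theta functions with Ratner's theorem is due to Marklof [Ma]; see also [KMW]. Inequality (8) below is a linear-algebra version of the repulsion principle of [BG, Mü1, RM]. To pass the critical exponent we bring in the determinant method of Bombieri and Pila [BP].

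## 2. Preliminaries

In §§2–5 we assume (S), $R\ge2$ and $n>2R$. Implied constants may depend on $Q$. Exterior and tensor powers carry their Euclidean norms. We have
$$g_T(\alpha)g_{T'}(\alpha')=g_{TT'}(\alpha'+\alpha/T'^2).\tag{1}$$
For bounded $\alpha$, $T\ge1$ and $v\in\bigwedge^k\mathbb R^{2n}$,
$$|g_T(\alpha)v|\gg T^{-\min(k,\,2n-k)}|v|.\tag{2}$$

We use the following standard facts.

- For primitive sublattices, with the sum replaced by its saturation, [EMM, Lemma 5.6] gives
$$|\Delta\cap\Delta'|\,|\Delta+\Delta'|\le|\Delta|\,|\Delta'|.\tag{3}$$
- In a symplectic lattice, the symplectic complement of a primitive sublattice satisfies $|\Delta^\perp|=|\Delta|$.
- By Minkowski reduction, any unit ball contains $O(H(\Lambda))$ points of $\Lambda$, and $\Lambda=g\mathbb Z^{2n}$ for some $g$ with $\|g^{-1}\|\ll H(\Lambda)$.
- Remez's inequality: if a real polynomial $F$ has degree at most $d$ and coefficient norm $1$, then $\{|F|\le\eta\}$ meets any fixed cube in volume $O_d(\eta^{1/d})$.

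Smoothness enters only through the next lemma.

**Lemma 5.**

(a) *$\operatorname{rank}A(\alpha)\ge n-R+1$ for every $\alpha\in\mathbb C^R\setminus\{0\}$.*

(b) *$|\det A(\theta)|^{-1/2}$ is integrable on the unit sphere of $\mathbb R^R$.*

(c) *Let $\alpha_0,\alpha_1\in\mathbb R^R$ be linearly independent, with $A(\alpha_0)$ invertible. Put $B=A(\alpha_0)^{-1}A(\alpha_1)$. If $x\in\mathbb R^n$ and $Q(e^{tB}x)=0$ for all real $t$, then $x=0$.*

*Proof.* (a) Complete $\alpha\cdot Q$ to a spanning set of the pencil with $R-1$ further forms. If $\dim\ker A(\alpha)\ge R$, these forms have a common nonzero zero in the kernel. This contradicts (S).

(b) For nonnegative $\psi\in C_c^\infty(\mathbb C^R\setminus\{0\})$ consider
$$F(\lambda)=\int_{\mathbb C^R}\int_{\mathbb C^n}\psi(\theta)\exp\big(-|x|^2+i\lambda\operatorname{Re}(x^TA(\theta)x)\big)\,dx\,d\theta .$$
By (S), the phase has no critical point in $(\theta,x)$ with $\theta\ne0$ and $x\neq0$. Partition smoothly into dyadic ranges $|x|\asymp t$, rescale $x$, and integrate by parts. Each range contributes $O(t^{2n}\min(1,(\lambda t^2)^{-n-1}))$. Hence $F(\lambda)\ll\lambda^{-n}$.

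A unitary change of variables turns $x^TA(\theta)x$ into $\sum s_jx_j^2$, where the $s_j$ are the singular values of $A(\theta)$. Thus
$$\lambda^nF(\lambda)=\pi^n\int\psi(\theta)\prod_j(\lambda^{-2}+s_j^2)^{-1/2}\,d\theta.$$
Letting $\lambda\to\infty$ shows that $|\det A|^{-1}$ is locally integrable on $\mathbb C^R\setminus\{0\}$.

Take a resolution of singularities of $\det A$ defined over $\mathbb R$ (Hironaka). Near a real point not lying over $0$, the pullback of $\det A$ and the Jacobian are units times $\prod y_j^{a_j}$ and $\prod y_j^{b_j}$. Complex integrability gives $2b_j-a_j>-2$. So $b_j-a_j/2>-1$, which gives local integrability of $|\det A|^{-1/2}$ on $\mathbb R^R\setminus\{0\}$. Homogeneity now gives (b).

(c) By analyticity, $Q(e^{tB}x)=0$ for complex $t$. Suppose $x\ne0$, and write $e^{tB}x=\sum_\mu e^{\mu t}p_\mu(t)$. The leading coefficient of each nonzero vector polynomial $p_\mu$ is a $\mu$-eigenvector of $B$. Let $t\to\infty$ along a ray on which the numbers $\operatorname{Re}(\mu t)$ are distinct. The projective limit is an eigenvector $y$ with $Q(y)=0$ and $A(\alpha_1-\mu\alpha_0)y=0$. This contradicts (S). ∎

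The indicator of $\{|\det A|\le\eta^2\}$ is at most $\eta|\det A|^{-1/2}$. So (b) and polar coordinates give, for $\eta>0$ and $Z\ge1$,
$$\operatorname{vol}\{\theta:|\det A(\theta)|\ll\eta^2,\ |\theta|\ge Z\eta^{2/n}\}\ll\eta^\kappa Z^{R-n/2}\le\eta^\kappa Z^{-1/2}.\tag{4}$$

When $A(\alpha_0)$ is invertible, put
$$X_\alpha(x,y)=(0,A(\alpha)x),\qquad Y(x,y)=(A(\alpha_0)^{-1}y,0),\qquad h(x,y)=(-x,y).$$
Then $(X_{\alpha_0},h,Y)$ is an $\mathfrak{sl}_2$-triple and $a_T=T^h$. With $B$ as in (c),
$$[Y,X_{\alpha_1}]=\operatorname{diag}(B,-B^T).\tag{5}$$
Below, "weight" means eigenvalue of $h$.

## 3. Contraction of one isotropic subspace

**Proposition 6.** *There is $c\in(0,\kappa)$ with the following property. If $v$ is a unit Plücker vector of a nonzero isotropic subspace $V\subset\mathbb R^{2n}$, then for $T\ge1$ and $\eta>0$,*
$$\operatorname{vol}\{\alpha\in[0,1]^R:|g_T(\alpha)v|\le\eta\}\ll\eta^\kappa(\eta T^n)^{-c}.\tag{6}$$
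*With $\beta=\kappa-c/2$, we also have*
$$\int_{[0,1]^R}|g_T(\alpha)v|^{-\beta}\,d\alpha\ll T^{-nc/2}.\tag{7}$$

*Proof.* **Step 1: a two-point inequality.** We show that for $\alpha,\alpha'\in[0,1]^R$,
$$|g_T(\alpha)v|\,|g_T(\alpha')v|\gg|\det A(\alpha'-\alpha)|.\tag{8}$$
Put $\theta=\alpha'-\alpha$ and $A=A(\theta)$. Choose a symmetric orthogonal matrix $\Sigma$ with $\Sigma A=(A^2)^{1/2}$. For $z=(x,y)$ and $z'=(x',y')$ define
$$\Psi(z,z')=x^T\Sigma(y'+Ax')-y^T\Sigma x'+y^Ty'.$$
Then
$$|\Psi(z,z')|\ll|a_Tz|\,|a_Tu(\theta)z'|,\qquad\Psi(z,z)=x^T(A^2)^{1/2}x+|y|^2 .$$
Let $(z_i)$ be an orthonormal basis of $u(\alpha)V$. Since $|u(\alpha)v|\asymp1$, taking exterior powers in the first bound gives
$$|\det\Psi(z_i,z_j)|\ll|g_T(\alpha)v|\,|g_T(\alpha')v|.$$
Adding a skew-symmetric matrix to a positive semidefinite matrix cannot decrease its determinant. By eigenvalue interlacing, the determinant above is therefore at least $\prod_j\min(1,|\lambda_j|)\gg|\det A|$, where the $\lambda_j$ are the eigenvalues of $A$. This proves (8).

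**Step 2: expansion.** We show that
$$\operatorname{vol}\{\alpha\in[-1,1]^R:|g_T(\alpha)v|\le T^{1/2}\}\ll T^{-1/(2n)}.\tag{9}$$
Let $\pi_+$ be the projection onto positive weights, so that $|g_T(\alpha)v|\ge T|\pi_+u(\alpha)v|$. The polynomial $\alpha\mapsto\pi_+u(\alpha)v$ has degree at most $n$, and $v$ ranges over a compact set. By Remez's inequality, it suffices to show that this polynomial is never identically zero.

Suppose it is. Choose $\alpha_0$ with $A(\alpha_0)$ invertible, as Lemma 5(b) allows. Then $\pi_+X_{\alpha_0}^jv=0$ for all $j\ge0$. In a nontrivial irreducible $\mathfrak{sl}_2$-module, repeated application of $X_{\alpha_0}$ to any nonzero vector reaches a highest weight vector, which has positive weight. Hence $v$ is $\mathfrak{sl}_2$-invariant.

In particular $v$ has weight zero, so $u(\alpha)v-v=\pi_+u(\alpha)v=0$. Thus $V$ is stable under $h$, $Y$ and every $X_\alpha$. Stability under $h$ and $Y$ shows that $V_0=\{x:(x,0)\in V\}$ is nonzero. Stability under $YX_{\alpha_1}$ gives $BV_0\subset V_0$. For $x\in V_0$, isotropy applied to $(x,0)$ and $X_\alpha(x,0)$ gives $Q(x)=0$. This contradicts Lemma 5(c).

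**Step 3: proof of (6).** Let $E$ be the set in (6), and put $M=\eta T^n$. If $\eta\ge T^{1/2}$ and $c\le\kappa/(2n+1)$, the right side of (6) is at least $1$. So assume $\eta<T^{1/2}$.

Fix $\alpha_*\in E$ and $Z\ge1$, and put $r=Z\eta^{2/n}$. By (8) and (4), the part of $E$ outside $\mathcal C_*=\alpha_*+[-r,r]^R$ has volume $O(\eta^\kappa Z^{-1/2})$. Taking $Z=1$ gives $\operatorname{vol}E\ll\eta^\kappa$, so we may assume that $M$ is large. We claim that
$$\operatorname{vol}(E\cap\mathcal C_*)\ll r^RM^{-c_1},\qquad c_1=\frac1{2n(n+1)}.$$
If $r\ge1$, this follows from (9), because $M\le T^{n+1}$. If $r<1$, put
$$T_1=r^{-1/2},\qquad T_2=T/T_1\ge M^{1/n},\qquad v_1=g_{T_1}(\alpha_*)v.$$
By (2), $|v_1|\gg T_1^{-n}\ge\eta$. If $\alpha_*+r\theta\in E$, then (1) gives
$$|g_{T_2}(\theta)v_1|\le\eta\le T_2^{1/2}|v_1|.$$
The claim follows from (9) applied to $v_1/|v_1|$.

Hence $\operatorname{vol}E\ll\eta^\kappa(Z^{-1/2}+Z^RM^{-c_1})$. Taking $Z=M^{c_1/(2R)}$ proves (6). Summing (6) over dyadic $\eta\gg T^{-n}$, using (2), proves (7). ∎

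## 4. The determinant method

Let $v_0$ be a unit Plücker vector of $\mathbb R^n\times\{0\}$, and put $p(\alpha)=u(-\alpha)v_0$. This vector is contracted by $g_T(\alpha)$ at the maximal rate $T^{-n}$. Up to sign, its coordinates are all the minors of $A(\alpha)$, including the empty minor $1$.

**Proposition 7.** *There are $\tau\in(0,1)$ and $c_2,C_0>0$ such that the following holds for all large $T$. Let $\Lambda\subset\mathbb R^{2n}$ be a lattice with $H(\Lambda)\le T^\tau$. Let $\mathcal E$ be the set of $\alpha\in[0,1]^R$ for which there are $z\in\bigwedge^n\Lambda$ and $\lambda\in\mathbb R$ with*
$$1\le|\lambda|\le T^{n+\tau},\qquad|z-\lambda p(\alpha)|\le T^{-C_0}.$$
*Then the $T^{-2}$-neighbourhood of $\mathcal E$ in the maximum norm has volume $O(T^{-c_2})$.*

*Proof.* Put $r_0=n-R+1$. By Lemma 5(a) and the Nullstellensatz, the ideal generated by the $r_0\times r_0$ minors of $A(\alpha)$ contains all monomials of some degree $d_0$. By induction, each monomial of degree at most $d$ is a linear combination of terms, each a product of at most $d/r_0$ such minors and a monomial of degree less than $d_0$. Each coordinate of $\alpha$ is itself a linear combination of entries of $A(\alpha)$.

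So, with $D=\lfloor d/r_0\rfloor+d_0$, there is a linear map $\pi$ such that
$$\pi\big(p(\alpha)^{\otimes D}\big)=\mathbf m(\alpha),$$
where $\mathbf m(\alpha)$ lists the $N=\binom{d+R}{R}$ monomials of degree at most $d$. Their average degree is $dR/(R+1)$.

The inequality $n/r_0<2R/(R+1)$ is equivalent to $(R-1)(n-2R)>0$, which holds by assumption. We can therefore fix $d$ large and $\tau$ small so that
$$\big(n+(n+1)\tau\big)D<(2-\tau)\frac{dR}{R+1}.\tag{10}$$
Put $C_0=2Nd$ and $r=T^{-2+\tau}$. Cover $[0,1]^R$ by $O(r^{-R})$ cubes of side $r$, and fix one of them, $\mathcal C_*$, with centre $\alpha_*$.

Take any points $\alpha_1,\dots,\alpha_N\in\mathcal E\cap\mathcal C_*$, with associated $z_i,\lambda_i$. Expand each $p(\alpha_i)^{\otimes D}$ in its Taylor series at $\alpha_*$. In the wedge product of these $N$ vectors, only terms with $N$ distinct multi-indices survive. Such terms have total degree at least $NdR/(R+1)$, so the wedge product is $O(r^{NdR/(R+1)})$. Since $z_i/\lambda_i=p(\alpha_i)+O(T^{-C_0})$, inequality (10) gives
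$$\big|z_1^{\otimes D}\wedge\dots\wedge z_N^{\otimes D}\big|\ll T^{(n+\tau)DN}r^{NdR/(R+1)}=o\big(T^{-\tau nDN}\big).$$

Write $\Lambda=g\mathbb Z^{2n}$ with $\|g^{-1}\|\ll T^\tau$. Applying $g^{-1}$ to this wedge product gives an integer vector of norm $o(1)$, which must vanish. So the $z_i^{\otimes D}$ are linearly dependent. Applying $\pi$ gives
$$\det\big(\mathbf m(\alpha_1),\dots,\mathbf m(\alpha_N)\big)\ll T^{-C_0}.$$

This holds for every $N$-tuple. Choose $N$ vectors successively in the closure of $\mathbf m(\mathcal E\cap\mathcal C_*)$, each as far as possible from the span of its predecessors. The distances are nonincreasing and their product is $O(T^{-C_0})$, so the last is $O(T^{-2d})$. Hence some polynomial $F$, of degree at most $d$ and coefficient norm $1$, is $O(T^{-2d})$ on $\mathcal E\cap\mathcal C_*$.

The polynomial $y\mapsto F(\alpha_*+ry)$ has coefficient norm $\gg r^d$. After normalization it is $O(T^{-\tau})$ on the rescaled set, and hence on the $T^{-\tau}$-neighbourhood of that set. By Remez's inequality, the $T^{-2}$-neighbourhood of $\mathcal E\cap\mathcal C_*$ has volume $O(r^RT^{-\tau/d})$. Summing over the cubes gives the result with $c_2=\tau/d$. ∎

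## 5. Proof of Theorem 4

We choose a small $\varepsilon\le c/(3n)$ and then a large integer $b$. Write $\mathcal C=\alpha_*+[0,1)^R$ and $\Lambda_0=u(\alpha_*)\mathbb Z^{2n}$. This lattice depends only on $A(\alpha_*)$ modulo integer matrices, so $H(\Lambda_0)\ll1$.

Define a random walk by $\Lambda_{j+1}=g_b(\theta_j)\Lambda_j$, where the $\theta_j$ are independent and uniform in $b^{-2}\mathbb Z^R\cap[0,1)^R$. By (1), conditionally on the walk up to time $i$,
$$\Lambda_{i+j}=g_T(\alpha)\Lambda_i,\qquad T=b^j,$$
with $\alpha$ uniform in $T^{-2}\mathbb Z^R\cap[0,1)^R$.

Changing $\alpha$ by $O(T^{-2})$ multiplies $g_T(\alpha)$ on the left by a bounded matrix. So (6) and (7) hold for these discrete averages, with constants independent of $b$. It also follows that it suffices to bound $\Pr(H(\Lambda_\ell)\ge K)$ for $P=b^\ell$. We may assume that $K$ is large.

**Step 1: excursions.** Let $\omega\ge1$ bound the norms of $g_b(\theta)^{\pm1}$ on all exterior powers, for $\theta\in[0,1]^R$. For a primitive sublattice $\Delta$ of rank $k$ in a symplectic lattice $\Lambda$, put
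$$f(\Delta)=(2\omega^2)^{-k(2n-k)}|\Delta|^{-1},\qquad f^*(\Lambda)=\max_\Delta f(\Delta)\asymp_bH(\Lambda).$$
Call $\Delta$ *nearly maximal* if $f(\Delta)\ge\omega^{-2}f^*(\Lambda)$. If $\Delta,\Delta'$ are not nested, then (3) and the strict concavity of $k(2n-k)$ give
$$f(\Delta\cap\Delta')f(\Delta+\Delta')\ge4\omega^4f(\Delta)f(\Delta').$$
So the nearly maximal sublattices form a chain. Since $f(\Delta^\perp)=f(\Delta)$, each of them is isotropic or has isotropic complement.

By the choice of $\omega$, the maximum $f^*(g_b(\theta)\Lambda)$ is attained at the image of a nearly maximal $\Delta$. Passing to the complement if necessary, we take $\Delta$ isotropic. If $f^*(\Lambda)>\omega^2$, then $\Delta\ne\{0\}$, and there are at most $n$ candidates. For $b$ large, (7) therefore gives
$$\mathbb E\big[f^*(\Lambda_{j+1})^\beta\mid\Lambda_j\big]\le b^{-n(c/2-\varepsilon)}f^*(\Lambda_j)^\beta\qquad\text{whenever }f^*(\Lambda_j)>\omega^2 .$$

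From now on constants may depend on $b$. Let $\mathcal K=\{f^*\le C_b\}$, where $C_b\ge\omega^2$ is large enough that $\Lambda_0\in\mathcal K$. Let $\mathcal A_i$ be the event that $H(\Lambda_\ell)\ge K$ and that the last visit to $\mathcal K$ up to time $\ell$ occurs at time $i$. Put $U=b^{\ell-i}$.

By (2), $\mathcal A_i$ is empty unless $U^n\gg K$. Iterating the last inequality and applying Markov's inequality gives
$$\Pr(\mathcal A_i\mid\Lambda_0,\dots,\Lambda_i)\ll K^{-\beta}U^{-n(c/2-\varepsilon)}\ll K^{-\kappa+\varepsilon}(K/U^n)^{c/4}.\tag{11}$$
Summing over $i$, we obtain, for all $\ell$ and all $K\ge1$,
$$\Pr(H(\Lambda_\ell)\ge K)\ll K^{-\kappa+\varepsilon}.\tag{12}$$

**Step 2: the range $K\le P^{n-1/3}$.** Put
$$\gamma=\frac1{4n^2(n+C_0)},\qquad s=\frac{\gamma\tau}2.$$
These numbers do not depend on $\varepsilon$ or $b$. By (11), the indices $i$ with $U^n>K^{1+s}$ contribute $O(K^{-\kappa+\varepsilon-sc/4})$.

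Fix $i$ with $K\ll U^n\le K^{1+s}$. Call $\Lambda_i$ *exceptional* if it lies in $\mathcal K$ and has a sublattice whose Plücker vector $v$ satisfies $|g_U(\theta)v|\le1/K$ for some $\theta\in[0,1]^R$. The event $\mathcal A_i$ forces $\Lambda_i$ to be exceptional. We show that this is unlikely.

Suppose $\Lambda_i$ is exceptional. Since $|v|\gg1$ and $U^{n-1}=o(K)$, the sublattice has rank $n$ by (2). Write $u(\theta)v=\lambda v_0+v'$ with $v'\perp v_0$. All weights in $v'$ are at least $2-n$. Therefore
$$|v'|\le U^{n-2}/K\ll K^{-1/n},\qquad1\ll|\lambda|\le U^n/K\le K^s.$$

Let $T=b^j$ be the largest power of $b$ not exceeding $K^\gamma$. We have $j\le i$, because
$$b^{ni}=P^n/U^n\ge K^{1/(3n)-s}\ge K^{1/(4n)}.$$
Write $\Lambda_i=g_T(\alpha)\Lambda_{i-j}$, and put $\alpha'=\alpha+\theta/T^2\in[0,1]^R$. By (1), the vector $z=g_T(\alpha)^{-1}v\in\bigwedge^n\Lambda_{i-j}$ satisfies
$$z=g_T(\alpha')^{-1}(\lambda v_0+v')=\lambda T^np(\alpha')+O(T^nK^{-1/n}).$$
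For large $K$ the error is at most $T^{-C_0}$, and $1\le|\lambda T^n|\le T^{n+\tau}$. So the grid cell of $\alpha$ meets the set $\mathcal E$ attached to $\Lambda_{i-j}$ in Proposition 7.

Conditionally on $\Lambda_{i-j}$, this has probability $O(T^{-c_2})$, provided that $H(\Lambda_{i-j})\le T^\tau$. By (12), the proviso fails with probability $O(T^{-\tau\kappa/2})$. Hence $\Lambda_i$ is exceptional with probability $O(K^{-c_3})$, where $c_3=\gamma\min(c_2,\tau\kappa/2)$ does not depend on $\varepsilon$ or $b$.

Multiply by (11) and sum over $i$. Taking $\varepsilon<\min(sc/4,c_3)$, we obtain $\delta_1>0$ such that
$$\Pr(H(\Lambda_\ell)\ge K)\ll K^{-\kappa-\delta_1}\qquad(1\le K\le P^{n-1/3}).\tag{13}$$

**Step 3: the range $K>P^{n-1/3}$.** Write $K=P^n/M$. Since $H(\Lambda_\ell)\ll P^n$, we may assume that $1\le M<P^{1/3}$ and that $P$ is large. Let $T=b^j\le P$ be the least power of $b$ that is at least $C_1M$, where $C_1$ is a large constant.

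By (2), sublattices of $\Lambda_j$ of rank other than $n$ have covolume at least $c_4T^{1-n}$, for some $c_4>0$. By (3), at most one primitive sublattice has smaller covolume. If it exists, it equals its symplectic complement, so it is isotropic, and its covolume is $1/H(\Lambda_j)$.

Suppose $H(\Lambda_\ell)\ge K$. The sublattice responsible pulls back to one of covolume $O(MT^{-n})$ in $\Lambda_j$. For $C_1$ large, this is the distinguished sublattice just described. In particular, $H(\Lambda_j)\in[T^n/M',2T^n/M')$ for a power of two $M'$ with $1\ll M'\ll M$.

Condition on $\Lambda_j$, and apply (6) at scale $P/T$ with $\eta=2T^n/(M'K)$. This gives
$$\Pr(H(\Lambda_\ell)\ge K)\ll K^{-\kappa}\sum_{M'}\Big(\frac{M'}M\Big)^c\Big(\frac{T^n}{M'}\Big)^\kappa\Pr\Big(H(\Lambda_j)\ge\frac{T^n}{M'}\Big).$$
Recall that $T\asymp M$. By (13), the terms with $M'\ge T^{1/3}$ sum to $O(T^{-\delta_1})$. By (12), the others sum to $O(T^{n\varepsilon-2c/3})=O(T^{-c/3})$. The probability is therefore $O(K^{-\kappa}M^{-\delta})$, with $\delta=\min(\delta_1,c/3)$. ∎

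## 6. Cancellation at bounded height

From now on $n\ge4R$. Write $H_\alpha=H(g_P(\alpha)\mathbb Z^{2n})$. Squaring $S(\alpha)$ and applying Poisson summation gives
$$|S(\alpha)|^2\le P^n\sum_{z\in g_P(\alpha)\mathbb Z^{2n}}|W(z)|,\qquad W(x,y)=\int w(t+x)\overline{w(t)}\,e(t\cdot y)\,dt.$$
The function $W$ is Schwartz, so
$$|S(\alpha)|\ll_wP^{n/2}H_\alpha^{1/2}.\tag{14}$$
For $w$ supported in a fixed ball, the constant is bounded by a fixed $C^k$-norm of $w$.

Let $\mathcal B$ be a fixed ball containing $0$ and $\operatorname{supp}\varphi$. Note that $1\le H_\alpha\ll P^n$, and that for $K\ll P^n$,
$$P^{2R-n/2}K^{1/2-\kappa}=(K/P^n)^{1/2-\kappa}\ll1.$$
Summing Theorem 4 dyadically therefore gives, for $K,M\ge1$,
$$P^{2R-n}\int_{\mathcal B}|S|\ll_w1,\qquad P^{2R-n}\int_{\mathcal B\cap\{K\le H_\alpha\le P^n/M\}}|S|\ll_wK^{-\delta}+M^{-\delta}.\tag{15}$$

Fix a continuous $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

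**Proposition 8.** *Let $n=4R$. Every sequence of pairs $(P,\xi)$ with $P\to\infty$ and $|\xi|\le CP^2$ has a subsequence along which*
$$\lim_{K\to\infty}\ \lim_{P\to\infty}P^{-n/2}\int\varphi(\alpha)S(\alpha)e(-\alpha\cdot\xi)\chi(H_\alpha/K)\,d\alpha=0 .$$

We first state the three results used in the proof. Let $\widetilde G$ be the metaplectic double cover of $\mathrm{Sp}_{2n}(\mathbb R)$. Lift $a_P$ and $u(\alpha)$ to $\widetilde G$ by the exponential map. When $A(\alpha_0)$ is invertible, let $L(\alpha_0)\subset\widetilde G$ be the connected subgroup with Lie algebra $\langle X_{\alpha_0},h,Y\rangle$. It is a finite cover of $\mathrm{SL}_2(\mathbb R)$.

**The Weil representation** (see [LV]). The group $\widetilde G$ acts continuously on Schwartz functions and tempered distributions on $\mathbb R^n$ by a representation $\rho$ with
$$\rho(u(\alpha))F=e(\alpha\cdot Q)F,\qquad\rho\big(\exp\operatorname{diag}(B,-B^T)\big)F(x)=e^{-\operatorname{tr}B/2}F(e^{-B}x)$$
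for every real matrix $B$. The Dirac comb $\delta_{x_0+\mathbb Z^n}$ is fixed by a finite-index subgroup $\Gamma$ of the preimage of $\mathrm{Sp}_{2n}(\mathbb Z)$. This is the transformation law for theta series with rational characteristic.

**The theorems of Ratner [Ra] and Shah [Sh, Theorem 1.4].** For every $y\in\widetilde G/\Gamma$, the closure of $L(\alpha_0)y$ is homogeneous and carries a homogeneous probability measure $m_y$ invariant under $L(\alpha_0)$. For $F\in C_c(\widetilde G/\Gamma)$ and $t_1<t_2$,
$$\int_{t_1}^{t_2}F(a_Pu(t\alpha_0)y)\,dt\longrightarrow(t_2-t_1)\int F\,dm_y\qquad(P\to\infty).$$
Shah states this for the powers of one element $a_P$. The continuous version follows because $m_y$ is invariant under all $a_P$.

**The Howe–Moore theorem [HM].** In a unitary representation of $L(\alpha_0)$ without nonzero invariant vectors, matrix coefficients vanish at infinity. Consequently, in any unitary representation, an eigenvector of the group $\{u(t\alpha_0)\}$ is $L(\alpha_0)$-invariant.

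*Proof of Proposition 8.* Define a continuous function on $\widetilde G/\Gamma$ by
$$\Theta_w(g\Gamma)=\langle\rho(g)\delta_{x_0+\mathbb Z^n},w\rangle,$$
where the brackets denote evaluation of a distribution. Then $\Theta_w(g_P(\alpha)\Gamma)=P^{-n/2}S(\alpha)$. The height $H$ is continuous on $\widetilde G/\Gamma$, and it is proper by Mahler's criterion.

Let $\mu_P$ and $\nu_P$ be the images of the measures
$$1_{\mathcal B}(\alpha)\,d\alpha\qquad\text{and}\qquad\varphi(\alpha)e(-\alpha\cdot\xi)\,d\alpha$$
under $\alpha\mapsto g_P(\alpha)\Gamma$. Slice $\mathcal B$ into segments parallel to $\alpha_0$. By Shah's theorem and dominated convergence, $\mu_P$ converges to a finite $L(\alpha_0)$-invariant measure $\mu$. The limit does not depend on the slicing, so $\mu$ is invariant under every $L(\alpha_0)$.

Pass to a subsequence along which $\xi/P^2\to\zeta$ and $\nu_P\to\nu$ vaguely. Since $|\nu_P|\le\|\varphi\|_\infty\mu_P$, we have $\nu=\psi\mu$ with $\psi\in L^\infty(\mu)$.

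The identity $u(\theta)g_P(\alpha)=g_P(\alpha+\theta/P^2)$ and the uniform continuity of $\varphi$ give $u(\theta)_*\nu=e(\theta\cdot\zeta)\nu$. So $\psi\in L^2(\mu)$ is zero or an eigenvector of each group $\{u(t\alpha_0)\}$. By Howe–Moore, $\nu$ is invariant under every $L(\alpha_0)$.

The stabilizer of $\nu$ is a closed subgroup, and the $\alpha_0$ with $A(\alpha_0)$ invertible span $\mathbb R^R$. The Lie algebra of the stabilizer therefore contains $h$, $Y$ and every $X_\alpha$. By (5), it also contains $\operatorname{diag}(B,-B^T)$, for a matrix $B$ as in Lemma 5(c).

The first bound in (15) gives $\int|\Theta_w|\,d\mu\ll_w1$, with the same dependence on $w$ as in (14). Hence
$$\mathcal D(w)=\int\Theta_w\,d\nu$$
defines a distribution on $\mathbb R^n$. The invariance of $\nu$ has three consequences.

1. We have $e(\alpha\cdot Q)\mathcal D=\mathcal D$ for all $\alpha$. So $\mathcal D$ is supported on $\{Q=0\}$.
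2. The support of $\mathcal D$ is invariant under every $e^{tB}$. By Lemma 5(c), it is contained in $\{0\}$.
3. Invariance under $a_P$ makes $\mathcal D$ homogeneous of degree $-n/2$.

A distribution supported at $0$ is a finite sum of homogeneous distributions of degrees at most $-n$. Thus $\mathcal D=0$.

The inner limit in the proposition equals $\int\Theta_w\,\chi(H/K)\,d\nu$. By dominated convergence, this tends to $\mathcal D(w)=0$ as $K\to\infty$. ∎

## 7. Proofs of Theorems 1–3

### Proof of Theorem 3

Let $a\in\mathcal R$. Splitting into residue classes and passing to the limit in Riemann sums gives
$$P^{-n}S(a+\theta/P^2)\longrightarrow G(a)I_w(\theta),\tag{16}$$
locally uniformly in $\theta$. For fixed $Z$, finitely many balls $|\alpha-a|\le Z/P^2$ are disjoint once $P$ is large. So the first bound in (15), applied to a larger ball, gives
$$\sum_{a\in\mathcal R\cap\mathcal B}|G(a)|\int_{\mathbb R^R}|I_w|\ll_w1 .$$
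Since $G(0)=1$, the function $I_w$ is integrable. Choosing a weight with $I_w(0)\ne0$ shows that $\sum_{a\in\mathcal R\cap\mathcal B}|G(a)|$ converges.

Next we locate the very large heights. Fix $M\ge1$, and suppose that $\alpha\in\mathcal B$ and $H_\alpha>P^n/M$, with $P$ large. By (2), the sublattice of $\mathbb Z^{2n}$ responsible has rank $n$. As in Step 2 of §5, its Plücker vector is
$$v=\lambda p(\alpha)+O(M/P^2),\qquad1\ll|\lambda|\le M.$$
The vector $v$ is integral, and the coordinates of $p(\alpha)$ include, up to sign, $1$ and the entries of $A(\alpha)$. Hence $A(\alpha)$ is within $O_M(P^{-2})$ of a rational matrix with denominator at most $M+1$.

Only finitely many such matrices can arise. For large $P$ they must lie in the closed subspace $A(\mathbb R^R)$. Since $A$ is injective, $\alpha$ is within $O_M(P^{-2})$ of a finite set $\mathcal F_M\subset\mathcal R$ that does not depend on $P$.

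Choose a finite set $\mathcal F$ with $\mathcal F_M\subset\mathcal F\subset\mathcal R$, and a large number $Z$. Let $\mathfrak M$ be the union of the balls $|\alpha-a|\le Z/P^2$ for $a\in\mathcal F$. By (16), the contribution of $\mathfrak M$ to the left side of Theorem 3 is
$$\sum_{a\in\mathcal F}\varphi(a)G(a)e(-a\cdot\xi)\int_{|\theta|\le Z}I_w(\theta)e(-\theta\cdot\xi/P^2)\,d\theta+o(1),$$
uniformly in $\xi$. Take $\mathcal F$ and $Z$ large in terms of $M$. Then this is within $1/M+o(1)$ of the claimed main term, and $H_\alpha\le P^n/M$ on $\mathcal B\setminus\mathfrak M$.

On $\mathcal B\setminus\mathfrak M$, split the integrand using $\chi(H_\alpha/K)$ and $1-\chi(H_\alpha/K)$. By (15), the second part contributes $O(K^{-\delta}+M^{-\delta})$. For the first part there are two cases.

- If $n>4R$, it contributes $O_K(P^{2R-n/2})=o(1)$, by (14).
- If $n=4R$, we extend it over $\mathfrak M$ at a cost of $O_K(\operatorname{vol}\mathfrak M)=o(1)$, and apply Proposition 8.

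Let $P\to\infty$ along the subsequence, then $K\to\infty$, and then $M\to\infty$. We find that every sequence of pairs $(P,\xi)$ has a subsequence on which the error tends to zero. This proves the uniform statement. ∎

### The real density

By Fourier inversion, $J_w$ is the continuous density of the image of $w(x)\,dx$ under $Q$. So $w\mapsto J_w(0)$ is a positive functional, and $\sigma_\infty$ is a Radon measure.

A change of variables gives $\sigma_\infty(tE)=t^{n-2R}\sigma_\infty(E)$. Thus $\{0\}$ and $\partial\Omega$ are null sets. Away from $0$, the map $Q$ is a submersion along $\{Q=0\}$, so $\sigma_\infty$ has a positive smooth density on that manifold. Since $\partial\Omega$ is null, for fixed targets we may replace $w$ by $1_\Omega$, approximating from above and below.

### Proof of Theorem 1

Take $x_0=0$. Here $\mathcal R=\{0\}$. Let $f$ be continuous and integrable, with compactly supported Fourier transform. Theorem 3 with $\varphi=\hat f$ gives
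$$\sum_xw(x/P)f(Q(x)-\xi)=\Big(J_w(\xi/P^2)\int f+o(1)\Big)P^{n-2R},$$
uniformly for $|\xi|\le CP^2$.

The indicator of a box has majorants and minorants of this type that are arbitrarily close to it in $L^1$, for instance Selberg's. So for $w\ge0$ the same formula holds with $f=1_{\mathcal I}$. Taking $\xi=0$ and approximating $1_\Omega$ proves the asymptotic formula.

If $Q$ has a nonzero real zero, choose $w\ge0$ supported in the Euclidean unit ball with $J_w(0)>0$. By continuity, $J_w\gg1$ on some ball $|\zeta|\le c_Q$. Taking arbitrarily small boxes $\mathcal I$ around $0$ proves the remaining assertions. ∎

### Proof of Theorem 2

Here $\mathcal R=\mathbb Q^R$. Take $x_0=0$, and choose $\varphi\in C_c(\mathbb R^R)$ with $\sum_{k\in\mathbb Z^R}\varphi(\alpha+k)=1$. For $\xi=m$, the integral in Theorem 3 is then exactly the weighted number of solutions of $Q(x)=m$. The series becomes
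$$\mathfrak S(m)=\sum_{a\in\mathbb Q^R/\mathbb Z^R}G(a)e(-a\cdot m).$$
If $|m|>CP^2$, with $C$ large in terms of $w$, both the count and $J_w(m/P^2)$ vanish. This proves the first formula. The second follows by approximating $1_\Omega$.

The singular series converges absolutely. By the Chinese remainder theorem it is therefore the absolutely convergent product of the $p$-adic densities, and it is positive when each factor is. Every nonzero $p$-adic zero of $Q$ is nonsingular by (S). So, by Hensel's lemma, the existence of such a zero makes the factor of $\mathfrak S(0)$ at $p$ positive. This proves the Hasse principle.

For weak approximation, take a nonzero real zero and primitive $p$-adic zeros $x_p$ for all $p$. Given $q\ge1$, choose $y\in\mathbb Z^n$ with $y\equiv x_p\pmod{q\mathbb Z_p}$ for all $p\mid q$. Apply the same argument to the system $q^2Q$ with $x_0=y/q$. This counts the integer zeros of $Q$ congruent to $y$ modulo $q$, and all the local factors are again positive. Taking $w\ge0$ concentrated near the given real zero produces a rational point close to the prescribed local points. ∎
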